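\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{latexsym,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}
\newcommand{\PGL}{\mathrm{PGL}_2(\R)}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title{K\"ahler groups measure equivalent to products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the K\"ahler groups that are measure equivalent to a product of $n$ non-Abelian free groups, or of any $n$
groups with positive first $\ell^2$-Betti numbers. Up to finite index and finite kernel they are lattices in $\PSL^n$.
For $n=1$ this is a theorem of Gromov and Gaboriau. It follows that among aspherical compact K\"ahler manifolds the
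quotients of the polydisc are characterized by the measure equivalence class of the fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Two countable groups are measure equivalent if they have commuting, free, measure-preserving actions on a non-zero standard
measure space, each with a fundamental domain of finite measure. Such a space is called a coupling. The model is a pair of
lattices acting on a locally compact group. Furman~\cite{F1} proved that a group measure equivalent to a lattice in a simple
Lie group of higher rank is itself such a lattice, up to finite groups. Lattices in $\PSL^n$ behave very differently. Their
class is that of the product $(F_2)^n$ of free groups. For $n=2$ it contains $\mathrm{SL}_2(\Z[1/p])$ and the simple groups
of Burger and Mozes~\cite{BMoz}, and to describe all its members is an open problem for every $n$; cf.~\cite{F2}.

For K\"ahler groups, that is, fundamental groups of compact K\"ahler manifolds, the answer is known if $n=1$:
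\begin{thm}{\rm (Gromov~\cite{G}, Gaboriau~\cite{Gab1})}\label{t:old}
A K\"ahler group that is measure equivalent to a group with positive first $\ell^2$-Betti number is, up to finite index and
finite kernel, a surface group of genus $\geq 2$.
\end{thm}
Gaboriau showed that the positivity of the first $\ell^2$-Betti number $\beta_1$ is preserved by measure equivalence, and
Gromov showed that it forces a fibration over a curve. As soon as there are two factors, $\beta_1$ vanishes. Nor need there be
any fibration, as the irreducible quotients of the polydisc show. We prove that these quotients account for everything new:
\begin{thm}\label{t:main}
A K\"ahler group is measure equivalent to a product of $n$ groups with positive first $\ell^2$-Betti numbers if and only if
it has a finite index subgroup that maps with finite kernel onto a lattice in $\PSL^n$.
\end{thm}
No integrability or mixing condition is imposed on the coupling, and the factors need not be finitely generated. They can be
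non-Abelian free groups, groups with infinitely many ends, or groups of deficiency at least two. By Margulis's arithmeticity
theorem, the groups in Theorem~\ref{t:main} are products of surface groups and of irreducible arithmetic lattices, up to finite
index and finite kernel. Together with strong rigidity this gives a uniformization theorem:
\begin{cor}\label{c:poly}
The universal covering of an aspherical compact K\"ahler manifold $X$ is biholomorphic to a polydisc if and only if $\pi_1(X)$
is measure equivalent to a product of non-Abelian free groups.
\end{cor}

The closest earlier results are of two kinds. Monod and Shalom~\cite{MS} proved that a torsion-free group orbit equivalent to a
product of free groups is itself a product, under irreducibility and mild mixing assumptions that exclude irreducible lattices.
The factorization theorems of Sako~\cite{Sako}, Hoff~\cite{Hoff} and Drimbe~\cite{Dr} compare product decompositions that are
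given in advance. In K\"ahler geometry, Delcroix~\cite{Del} excluded the Burger--Mozes groups, and the work of Delzant and
Py~\cite{DP} on cube complexes covers cocompact lattices in products of trees. These two results start from an action of the group
on a non-positively curved complex, which a measure equivalence does not provide.

Our proof has two steps. The first one does not involve the K\"ahler condition. All locally compact groups in this paper are
second countable.
\begin{thm}\label{t:envelope}
Let $\Gamma$ be a countable group measure equivalent to $\Lambda_1\times\ldots\times\Lambda_n$, where $\beta_1(\Lambda_j)>0$ for all $j$.
Then a finite index subgroup of $\Gamma$ maps with finite kernel onto a lattice in a product $G_1\times\ldots\times G_n$ of
unimodular locally compact groups with $\beta_1(G_j)>0$.
\end{thm}
The $G_j$ are constructed as groups of isometries of function spaces, and the construction reveals little about them. The formal
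properties of $\ell^2$-Betti numbers, however, recover for each $G_j$ the positivity of $\beta_1$ that $\Gamma$ has lost. This is all that
the second step needs.
\begin{thm}\label{t:lattice}
Let $G_1,\ldots,G_n$ be unimodular locally compact groups with $\beta_1(G_j)>0$. If a K\"ahler group maps with finite kernel onto a
lattice in $G_1\times\ldots\times G_n$, then it also maps with finite kernel onto a lattice in $\PGL^n$.
\end{thm}

Section~\ref{s:fiber} contains a fibration criterion, and Section~\ref{s:ell} lists the facts about $\ell^2$-Betti numbers that we use.
In Section~\ref{s:lattice} we extend Gromov's theorem to homomorphisms with dense image in a locally compact group, and deduce
Theorem~\ref{t:lattice}. Theorems~\ref{t:envelope} and~\ref{t:main} are proved in Section~\ref{s:main}, and Corollary~\ref{c:poly} in
Section~\ref{s:poly}.

\section{Fibrations and harmonic functions}\label{s:fiber}

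Let $X$ be a compact K\"ahler manifold with fundamental group $\Gamma$. By a fibration we mean a surjective holomorphic map
$f\colon X\longrightarrow C$ with connected fibers onto a smooth compact curve. The multiplicities of the fibers make $C$ an
orbifold, and there is an exact sequence
\begin{equation}\label{eq:orb}
1\longrightarrow N\longrightarrow \Gamma\longrightarrow \pi_1^{orb}(C)\longrightarrow 1 \ ,
\end{equation}
where $N$ is the image of the fundamental group of a regular fiber; see Catanese~\cite{Cat}.

We shall find fibrations with the help of two known results.
\begin{thm}{\rm (Napier--Ramachandran~\cite{NR})}\label{t:NR}
Let $\alpha_1$, $\alpha_2$ be linearly independent closed holomorphic one-forms of class $L^2$ on a connected complete K\"ahler
manifold of bounded geometry. If $\alpha_1\wedge\alpha_2=0$, then both forms are pulled back by a proper holomorphic map with
connected fibers onto a Riemann surface.
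\end{thm}
\begin{thm}{\rm (Jouanolou, Ghys~\cite{Ghys})}\label{t:JG}
If a possibly singular holomorphic foliation of codimension one on a compact connected complex manifold has infinitely many
invariant irreducible hypersurfaces, then it has a non-constant meromorphic first integral.
\end{thm}

On a covering of $X$, let $u$ be a real harmonic function of finite energy. Then $du$ is an $L^2$ harmonic form. Since the metric is
complete and K\"ahler, so is $\partial u$, which is therefore closed and holomorphic. It is bounded by elliptic regularity.
\begin{lem}{\rm (Gromov~\cite{G})}\label{l:cup}
If $u$ and $u'$ are harmonic functions of finite energy on a covering of $X$, then $\partial u\wedge\partial u'=0$.
\end{lem}
\begin{proof}
Let $u_T=\max (-T,\min (u,T))$. The form $u_T\,\partial u'$ is in $L^2$, and its differential converges in $L^2$ to
$du\wedge\partial u'$ as $T\to\infty$. Hence $du\wedge\partial u'$ is orthogonal to all $L^2$ harmonic forms. One of these is its
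own $(2,0)$-component $\partial u\wedge\partial u'$, which is holomorphic and in $L^2$. So this component vanishes.
\end{proof}

A subgroup $H\subset\Gamma$ is commensurated if $H\cap\gamma^{-1}H\gamma$ has finite index in $H$ for all $\gamma\in\Gamma$. We write $X_H$ for
the corresponding covering. The next statement is a variant of the criteria in~\cite{DG,NR}.
\begin{prop}\label{p:fiber}
Let $H\subset\Gamma$ be commensurated. Suppose that the real harmonic functions of finite energy on $X_H$ span a space of dimension
$\geq 3$ modulo constants. Then $X$ has a fibration such that $N\cap H$ has finite index in the kernel $N$ of~\eqref{eq:orb}.
\end{prop}
\begin{proof}
If $X$ is a curve, take the identity map. Otherwise choose two such functions $u_1$, $u_2$ for which $\partial u_1$ and $\partial u_2$ are
independent over $\C$. By Lemma~\ref{l:cup} and Theorem~\ref{t:NR} these forms are pulled back by a proper map
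$X_H\longrightarrow S$ onto a Riemann surface.

Let $\alpha$ be the lift of $\partial u_1$ to the universal covering. For $\gamma\in\Gamma$, both $u_1$ and $u_1\circ\gamma$ have finite energy
on the covering with group $H\cap\gamma^{-1}H\gamma$. Thus $\alpha\wedge\gamma^*\alpha=0$, and the foliation defined by $\alpha$ descends to $X$.
The fibers of $X_H\longrightarrow S$ project to compact invariant hypersurfaces that cover $X$. By Theorem~\ref{t:JG} there is a
non-constant meromorphic first integral.

Near any point $p$ we can write $\alpha=dh$ with $h$ holomorphic and non-constant. Every invariant germ of a hypersurface at $p$ lies in
$\{h=h(p)\}$, so there are only finitely many irreducible ones. Hence the first integral has no point of indeterminacy, and its Stein
factorization is a fibration $f\colon X\longrightarrow C$. A general fiber of $X_H\longrightarrow S$ is a finite covering of a regular
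fiber of $f$. So a finite index subgroup of the normal subgroup $N$ is contained in $H$.
\end{proof}

\section{Background on locally compact groups}\label{s:ell}

Petersen~\cite{Pet} defined $\ell^2$-Betti numbers $\beta_k(G)\in [0,\infty]$ for unimodular locally compact groups $G$, extending those of
countable groups. They depend on a normalization of Haar measure, but only their vanishing matters to us. We use the
convention $0\cdot\infty=0$.
\begin{thm}{\rm (Gaboriau~\cite{Gab1}, Petersen~\cite{Pet}, Kyed--Petersen--Vaes~\cite{KPV})}\label{t:formal}
\begin{enumerate}
\item The vanishing of $\beta_k$ is invariant under measure equivalence of countable groups, under passage between $G$ and a closed
subgroup of finite covolume, and under passage between $G$ and its quotient by a compact normal subgroup.
\item One has $\beta_k(G\times G')=\sum_{i+j=k}\beta_i(G)\beta_j(G')$. If $G$ is not compact, then $\beta_0(G)=0$. If $G$ is compact, then
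$\beta_k(G)=0$ for all $k\geq 1$.
\item If the amenable radical of $G$ is not compact, then $\beta_k(G)=0$ for all $k$.
\end{enumerate}
\end{thm}
In particular, a group with $\beta_1>0$ is not amenable. These properties reduce us to two cases.
\begin{lem}\label{l:structure}
If $\beta_1(G)>0$, then the amenable radical $R$ of $G$ is compact, and $G/R$ is either totally disconnected, or isomorphic to $\PSL$ or $\PGL$.
\end{lem}
\begin{proof}
The radical is compact by Theorem~\ref{t:formal}, and we may assume that it is trivial. By Burger and Monod~\cite[Thm.~3.3.3]{BMon}, $G$
then has an open normal subgroup of finite index of the form $L\times D$. Here $D$ is totally disconnected and $L$ is a product of
non-compact connected simple Lie groups with trivial centers. Suppose $L\neq 1$. By the K\"unneth formula $L$ is simple and $D$ is compact.
By Borel~\cite{Bor}, $\beta_1(L)>0$ forces $L=\PSL$. The centralizer of $L$ is a compact normal subgroup of $G$, hence trivial, and so $G$
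embeds in $\mathrm{Aut}(L)=\PGL$.
\end{proof}

Let $G$ be totally disconnected and compactly generated, and let $K_0$ be a compact open subgroup. Then $K_0\backslash G$ is the vertex
set of a connected, locally finite graph on which $G$ acts from the right, called a Cayley--Abels graph.
\begin{prop}{\rm (\cite{Gab2,Pet})}\label{p:HD}
If such a $G$ is unimodular and $\beta_1(G)>0$, then its Cayley--Abels graphs carry non-constant harmonic functions of finite energy.
\end{prop}

\section{K\"ahler lattices in products}\label{s:lattice}

For discrete $G$ the following is a form of Gromov's theorem~\cite{G}; cf.~\cite[Ch.~4]{ABCKT}.
\begin{thm}\label{t:dense}
Let $G$ be a totally disconnected unimodular locally compact group with $\beta_1(G)>0$ and without non-trivial compact normal subgroups.
Let $X$ be a compact K\"ahler manifold. Then every homomorphism $\rho\colon\pi_1(X)\longrightarrow G$ with dense image factors through
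$\pi_1^{orb}(C)$ for some fibration $X\longrightarrow C$.
\end{thm}
\begin{proof}
As $\Gamma=\pi_1(X)$ is finitely generated, $G$ is compactly generated. Fix a Cayley--Abels graph on $K_0\backslash G$, and let
$\mathcal D$ be the space of its real harmonic functions of finite energy, modulo constants. By Proposition~\ref{p:hill} below, or directly
by Proposition~\ref{p:HD}, this space is non-zero.\footnote{Only Proposition~\ref{p:HD} is needed here; Proposition~\ref{p:hill} records the
form in which it is used.}
\begin{prop}\label{p:hill}
There is a compact open subgroup $K\subset G$ whose fixed space in $\mathcal D$ has dimension at least three.
\end{prop}
\begin{proof}
By Proposition~\ref{p:HD}, $\mathcal D$ is a non-zero closed invariant subspace of the space of $\ell^2$-functions on the edges. Its matrix
coefficients vanish at infinity and $G$ is not compact, so it has infinite dimension. The vectors fixed by compact open subgroups are
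dense, and any three of them are fixed by a common one.
\end{proof}
Since $K$ has no non-trivial continuous homomorphism to $\R$, a class fixed by $K$ consists of $K$-invariant functions. Put
$H=\rho^{-1}(K)$. This is a commensurated subgroup, and $\Gamma/H=G/K$ by density.

The Schreier graph of $\Gamma$ on $G/K$ is not amenable. Otherwise $G/K$ would carry a $\Gamma$-invariant mean. Given a continuous affine
action of $G$ on a compact convex set, we could average the orbit of a $K$-fixed point with this mean. The result would be fixed by
$\Gamma$, and hence by $G$, although $G$ is not amenable. It follows that $X_H$ satisfies a linear isoperimetric inequality~\cite{Kan}, and by
Cheeger's inequality there is a constant $c$ with
\begin{equation}\label{eq:gap}
\int_{X_H} v^2\leq c\int_{X_H}\vert dv\vert^2 \qquad\text{for all } v\in W^{1,2}(X_H) \ .
\end{equation}

Let $\varphi$ be a $K$-invariant harmonic function of finite energy, viewed as a function on $G$. For fixed $s\in G$, the distance between the
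vertices $K_0g$ and $K_0sg$ does not depend on $g$. All cosets $K_0g$ have the same Haar measure, and so
\begin{equation}\label{eq:energy}
\sum_{gK\in G/K}\vert\varphi(sg)-\varphi(g)\vert^2=\frac{1}{\mathrm{vol}(K)}\int_G\vert\varphi(sg)-\varphi(g)\vert^2\, dg<\infty \ .
\end{equation}
On the universal covering choose a smooth function $\chi\geq 0$ with compact support, equal to one near a base point, whose translates form a
partition of unity. Then
$$
\tilde\varphi=\sum_{\gamma\in\Gamma}\varphi(\rho(\gamma)^{-1})\,\chi\circ\gamma^{-1}
$$
descends to $X_H$, where it has finite energy by~\eqref{eq:energy}. By~\eqref{eq:gap} the energy has a unique minimum $u$ on
$\tilde\varphi+W^{1,2}(X_H)$. This function is harmonic and depends linearly on $\varphi$. If $u$ is a constant $\kappa$, then $\tilde\varphi-\kappa$ is in
$L^2$. So $\varphi-\kappa$ lies in $L^2(G)$, and hence in $\ell^2(K_0\backslash G)$, and it vanishes by the maximum principle.

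Proposition~\ref{p:fiber} therefore applies to $H$. For the resulting fibration, $\rho(N)$ lies in finitely many cosets of $K$. Its closure is
compact, and it is normal in $G$ by density. Thus $\rho(N)$ is trivial.
\end{proof}

We now use the vanishing of $\ell^2$-Betti numbers to turn this factorization into an isomorphism. For discrete groups such an argument was
applied to the sequence~\eqref{eq:orb} by Kotschick~\cite{Kot}.
\begin{proof}[Proof of Theorem~\ref{t:lattice}]
Let $\Gamma=\pi_1(X)$, and let $\rho=(\rho_1,\ldots,\rho_n)$ be the given homomorphism. The closure of $\rho_j(\Gamma)$ has finite covolume in $G_j$. We
replace $G_j$ by this closure, and then divide by its amenable radical. By Theorem~\ref{t:formal} and Lemma~\ref{l:structure} the hypotheses are
preserved. Now every $\rho_j$ has dense image, and every $G_j$ is $\PSL$, $\PGL$, or as in Theorem~\ref{t:dense}.

Suppose that $G_1$, say, is of the last kind. Then $\rho_1$ factors through $Q=\Gamma/N=\pi_1^{orb}(C)$ for some fibration. As $G_1$ is not
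amenable, neither is $Q$. So $Q$ is a cocompact Fuchsian group. It has $\beta_1(Q)>0$ and no non-trivial finite normal subgroup.

Let $M$ be the closure of the image of $\Gamma$ in $G_2\times\ldots\times G_n$. Then $\rho(\Gamma)$ is a lattice in $G_1\times M$, and $\rho(N)$ is a discrete
normal subgroup of $M$. The finite kernel of $\rho$ has trivial image in $Q$, and so $Q=\rho(\Gamma)/\rho(N)$ is a lattice in
$$
G_1\times (M/\rho(N)) \ .
$$
If the second factor were not compact, then Theorem~\ref{t:formal} would give $\beta_1(Q)=0$. So it is compact, and $Q\longrightarrow G_1$ has finite kernel
and discrete image. Since the image is dense, this map is an isomorphism.

Thus every totally disconnected factor is a lattice in $\PSL$. The product of the $G_j$ is therefore a closed subgroup of finite covolume in
$\PGL^n$, and $\rho(\Gamma)$ is a lattice there.
\end{proof}

\section{The main results}\label{s:main}

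\subsection{Cocycles of product groups}

Let a countable group $\Lambda$ act on a probability space $Y$ preserving the measure, and let $c\colon\Lambda\times Y\longrightarrow\Delta$ be a cocycle with
values in a countable group. Null sets will be ignored. If $\Delta$ acts on a Polish space $E$, then $\Lambda$ acts on measurable maps
$f\colon Y\longrightarrow E$ by
$$
(\lambda f)(\lambda y)=c(\lambda,y)f(y) \ .
$$
Let $A\subset\Lambda$ be a subgroup and $Y'\subset Y$ an $A$-invariant subset. We call $c$ {\it bounded} on $A$ over $Y'$ if there is an $A$-invariant map
$Y'\longrightarrow\Prob(\Delta)$. We call it {\it amenable} on $A$ over $Y'$ if there are maps $f_k\colon Y'\longrightarrow\Prob(\Delta)$ with
$af_k-f_k\to 0$ in $L^1(Y'\times\Delta)$ for all $a\in A$. Both properties pass to invariant subsets and to countable unions, so each holds over a
maximal subset. If $A$ is a direct factor of $\Lambda$, then these maximal subsets are $\Lambda$-invariant.

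We call $c$ {\it onto} if, whenever there is a $\Lambda$-invariant map $Y'\longrightarrow E$ defined on a $\Lambda$-invariant set of positive measure, $E$ carries
a $\Delta$-invariant probability measure.

The next proof is Popa's spectral gap argument~\cite{Popa}, applied to the Gaussian deformation as in Peterson--Sinclair~\cite{PS}. Closely related
statements appear in~\cite{Hoff,Dr}.
\begin{lem}\label{l:gap}
Suppose that $\Lambda=A\times B$, that $\beta_1(\Delta)>0$, and that $c$ is onto. Then $Y$ is the union of the set over which $c$ is amenable on $A$ and the
set over which $c$ is bounded on $B$.
\end{lem}
\begin{proof}
If not, we restrict to the complement of the union, and so assume that both sets are null.

As $\beta_1(\Delta)>0$, there is an affine isometric action $\delta\cdot v=\delta v+b(\delta)$ of $\Delta$ on $V=\ell^2(\Delta;\R)$ without a fixed point, whose
linear part is the regular representation~\cite{PT}. Let $T=\R^{\Delta}$ with the product of the standard Gaussian measures, and let $\pi_0$ be the
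representation of $\Delta$ on $L^2(T)$ given by the shift. On the orthogonal complement of the constants it is contained in a multiple of the
regular representation. For $t\in\R$ we have the unitary representation
$$
\pi_t(\delta)=e^{it\langle b(\delta),\,\cdot\,\rangle}\,\pi_0(\delta) \ .
$$
Through $c$ it defines a representation of $\Lambda$ on $L^2(Y;L^2(T))=L^2(Y\times T)$, again denoted by $\pi_t$. The functions $w_t(\lambda)=\pi_t(\lambda)1$ have
modulus one, and $\pi_t(\lambda)=w_t(\lambda)\pi_0(\lambda)$. For $a\in A$ and $h\in B$, the equation $ah=ha$ gives
$w_t(a)\cdot\pi_0(a)w_t(h)=w_t(h)\cdot\pi_0(h)w_t(a)$. Hence
\begin{equation}\label{eq:almost}
\Vert\pi_0(a)w_t(h)-w_t(h)\Vert\leq 2\,\Vert w_t(a)-1\Vert \ .
\end{equation}
The right-hand side is independent of $h$ and tends to zero with $t$.

Let $P$ be the orthogonal projection onto $L^2(Y)$. We claim that for some $t>0$
\begin{equation}\label{eq:half}
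\Vert (1-P)w_t(h)\Vert^2\leq \tfrac12 \qquad\text{for all } h\in B \ .
\end{equation}
Otherwise there are $t_k\to 0$ and $h_k\in B$ such that $\xi_k=(1-P)w_{t_k}(h_k)$ has $\Vert\xi_k\Vert^2>\frac12$. By~\eqref{eq:almost} the $\xi_k$ are
asymptotically invariant under $\pi_0(A)$. Regard $\xi_k(y)$ as an $\ell^2$-function on $\Delta$ with values in a Hilbert space, and put
$f_k(y,\delta)=\Vert\xi_k(y)(\delta)\Vert^2$. The $f_k$ are asymptotically $A$-invariant in $L^1(Y\times\Delta)$. Their masses $m_k(y)=\sum_\delta f_k(y,\delta)$
satisfy $m_k\leq 1$ and $\int m_k>\frac12$. Passing to convex combinations of the tails of a subsequence, we may assume that $m_k$ converges in
$L^2(Y)$. The limit is $A$-invariant, and it is $\geq\frac14$ on a set of positive measure. Over this set the normalizations of the $f_k$ show that
$c$ is amenable on $A$. This contradiction proves the claim.

Fix $t$ as in~\eqref{eq:half}. The values of $Pw_t(h)$ have the form $\exp (-t^2\Vert b(\delta)\Vert^2/2)$, and so lie in $(0,1]$. Therefore
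$$
\langle\pi_t(h)1,1\rangle=\int_Y Pw_t(h)\geq\Vert Pw_t(h)\Vert^2\geq\tfrac12
$$
for all $h\in B$. The element $\eta$ of least norm in the closed convex hull of $\pi_t(B)1$ is thus non-zero, and it is $\pi_t(B)$-invariant.

For $v\in V$ put $e_v=e^{it\langle v,\,\cdot\,\rangle}\in L^2(T)$. These vectors span a dense subspace, and they satisfy $\pi_t(\delta)e_v=e_{\delta\cdot v}$ and
$\langle e_v,e_{v'}\rangle=\exp(-t^2\Vert v-v'\Vert^2/2)$. Whenever $\eta(y)\neq 0$, the function $v\mapsto\vert\langle\eta(y),e_v\rangle\vert$ is therefore continuous,
not identically zero, and tends to zero as $\Vert v\Vert\to\infty$. Let $s(y)$ be the circumcenter of the bounded open set on which it exceeds half its
supremum. Then $s$ is a $B$-invariant map to the affine space $V$, defined on a $B$-invariant set of positive measure. Patching together its
translates under $A$, we extend it to a $B$-invariant map on a $\Lambda$-invariant set.

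For $a\in A$ the map $as$ is also $B$-invariant. So $as-s$ is $B$-invariant for the linear action on $\ell^2(\Delta;\R)$. Over the set where it is non-zero,
its normalized square shows that $c$ is bounded on $B$. This set is null, and so $s$ is $\Lambda$-invariant. As $c$ is onto, the affine action preserves a
probability measure on $V$. A ball of measure $>\frac12$ meets all its translates. So the orbits are bounded and there is a fixed point, contrary
to our choice.
\end{proof}

\subsection{Matching the factors}

Let $\Sigma$ be a coupling of $\Gamma$ with $\Lambda=\Lambda_1\times\ldots\times\Lambda_n$, where $\beta_1(\Lambda_j)>0$. We normalize the measure $\mu$ on
$\Omega=\Sigma/\Lambda$ to be a probability measure. Then $\Sigma=\Omega\times\Lambda$, with $\Lambda$ acting by right translation and
$\gamma(x,\lambda)=(\gamma x,a(\gamma,x)\lambda)$ for a cocycle $a=(a_1,\ldots,a_n)$. Let $\Lambda^j$ be the product of the factors other than $\Lambda_j$, and put
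$$
Z_j=\Sigma/\Lambda^j=\Omega\times\Lambda_j \ .
$$
The group $\Gamma$ acts on $Z_j$ preserving the product of $\mu$ and counting measure, and $\Sigma$ is the fiber product of the $Z_j$ over $\Omega$. We write
$z\,\vert\, x$ if $z$ lies over $x\in\Omega$.
\begin{prop}\label{p:kernel}
After replacing $\Gamma$ by a finite index subgroup and $\Sigma$ by an invariant subset, there are $\Gamma$-invariant measurable functions
$p_j\colon Z_j\times Z_j\longrightarrow [0,1]$ such that almost everywhere
$$
\sum_{w\,\vert\, y}p_j(z,w)=1 \qquad\text{and}\qquad r_j(x,w):=\sum_{z\,\vert\, x}p_j(z,w)<\infty \ .
$$
\end{prop}
\begin{proof}
Following Furman~\cite{F1}, consider $\Theta=(\Sigma\times\Sigma)/\Gamma$. It is a coupling of $\Lambda$, acting on the first factor, with a copy $\Lambda'$ acting on the
second. Write $\Theta=Y\times\Lambda'$ with $Y=\Theta/\Lambda'$, and let $c=(c_1,\ldots,c_n)\colon\Lambda\times Y\longrightarrow\Lambda'$ be the cocycle. The $\Lambda$-invariant subsets
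of $Y$ correspond to the $\Gamma$-invariant subsets of $\Omega\times\Omega$.

Each $c_j$ is onto. Indeed, a $\Lambda$-invariant map $s\colon Y'\longrightarrow E$ gives the map $(y,\lambda')\mapsto\lambda'^{-1}s(y)$, which is $\Lambda'$-equivariant and
constant on $\Lambda$-orbits. It pushes the finite invariant measure on $(Y'\times\Lambda')/\Lambda$ forward to $E$.

Let $A_{ij}\subset\Omega\times\Omega$ be the set over which $c_j$ is amenable on $\Lambda_i$, and $B_{ij}$ the set over which $c_j$ is bounded on $\Lambda^i$. We have
\begin{equation}\label{eq:AB}
A_{ij}\cup B_{ij}=\Omega\times\Omega \ , \qquad B_{ij}\subset A_{kj} \ \text{ for } k\neq i \ , \qquad \bigcap_{j}A_{ij}=\emptyset \ .
\end{equation}
The first statement is Lemma~\ref{l:gap}, and the second holds because $\Lambda_k\subset\Lambda^i$. If the third failed, then products of the maps to the
$\Prob(\Lambda'_j)$ would give asymptotically $\Lambda_i$-invariant non-negative unit vectors in $L^1(\Theta)$. This is impossible, since $\Lambda_i$ is not amenable
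and acts freely on $\Theta$ with a fundamental domain.

Fix $(x,y)$, and mark the entry $(i,j)$ of an $n\times n$ matrix if $(x,y)\notin A_{ij}$. By~\eqref{eq:AB} every row has at least one mark and every column at
most one. So the marks form the graph of a permutation $\tau(x,y)$. Again by~\eqref{eq:AB}, we have $(x,y)\in B_{ij}$ if and only if $\tau(x,y)(i)=j$.

By definition, $B_{ij}$ is the largest invariant set over which there is a $\Gamma$-invariant function $p_{ij}\geq 0$ on $Z_i\times Z_j$ with
$\sum_{w\,\vert\, y}p_{ij}(z,w)=1$. Extend $p_{ij}$ by zero. The function
$$
(z,z')\longmapsto\int_{Z_j}p_{ij}(z,w)\,p_{jk}(w,z')\,dw
$$
on $Z_i\times Z_k$ is invariant. For $z\,\vert\, x$, its sum over all $z'\,\vert\, x'$ is the measure of the set of $y$ with $(x,y)\in B_{ij}$ and $(y,x')\in B_{jk}$.
Where this measure is positive we can divide by it, and conclude that $(x,x')\in B_{ik}$. Thus $\tau(x,x')=\tau(y,x')\,\tau(x,y)$ almost everywhere.

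Fixing a generic $x'$, we get $\tau(x,y)=\phi(y)^{-1}\phi(x)$ for a measurable map $\phi$ to the symmetric group. Since $\tau$ is invariant, $\Gamma$ permutes the
level sets of $\phi$ of positive measure. We replace $\Omega$ by one of them, $\Sigma$ by its preimage, and $\Gamma$ by its stabilizer. Then $\tau$ is the identity,
and we put $p_j=p_{jj}$.

The product of the $p_j$ is a function on $\Theta$ whose sum along each $\Lambda'$-orbit is one. It is therefore integrable, and its sum along almost every
$\Lambda$-orbit is finite. This means that for almost all $(x,y)$ we have $\prod_j r_j(x,w_j)<\infty$ for all $w_j\,\vert\, y$. No $r_j(x,\,\cdot\,)$ vanishes
identically over $y$, and so all the $r_j$ are finite.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:envelope} and~\ref{t:main}}

We make the replacement of Proposition~\ref{p:kernel}, fix $j$, and drop it from $Z_j$, $a_j$, $p_j$ and $r_j$ for the moment. Let $\mathcal P\subset L^1(Z)$ be the
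space of measurable maps $\Omega\longrightarrow\Prob(\Lambda_j)$. It is complete, separable and convex, and $\Gamma$ acts on it by isometries. The formula
$\Phi(z)=p(z,\,\cdot\,)$ defines an equivariant measurable map $\Phi\colon Z\longrightarrow\mathcal P$. Its essential range $\mathcal S$ is closed, invariant and non-empty.
For $f\in\mathcal P$ and a finite set $F\subset\Lambda_j$ we put $f[F]=\int_{\Omega\times F}f$.

\begin{lem}\label{l:bounded}
For $f\in\mathcal S$ and $F$ finite, the set of translates $\gamma f$ with $(\gamma f)[F]\geq\frac34$ is totally bounded.
\end{lem}
\begin{proof}
For $z\,\vert\, x$ and an integer $m$, put $p^m(z,w)=p(z,w)$ if $r(x,w)\leq m$, and $p^m(z,w)=0$ otherwise. Then
\begin{equation}\label{eq:mass}
\int_Z\int_{\Omega\times F}p^m(z,w)\,dw\,dz\leq m\,\vert F\vert \ .
\end{equation}
The sets $Z^m=\{z \ \vert \ \int_Z p^m(z,w)\,dw\geq\frac34\}$ are $\Gamma$-invariant, and they exhaust $Z$ because $r$ is finite. Given $0<\epsilon<\frac14$, we can
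therefore choose $m$ so that
$$
U=\{z\in Z^m \ \vert \ \Vert\Phi(z)-f\Vert<\epsilon\}
$$
has positive measure. If $(\gamma f)[F]\geq\frac34$ and $z\in\gamma U$, then $\Phi(z)[F]\geq\frac12$, and so the inner integral in~\eqref{eq:mass} is at least
$\frac14$. Hence the union of these sets $\gamma U$ has measure at most $4m\vert F\vert$. They all have the same measure, and those belonging to
$2\epsilon$-separated points $\gamma f$ are disjoint. This bounds the number of such points.
\end{proof}

Let $G_j$ be the closure of the image of $\Gamma$ in the isometry group of $\mathcal S$, with the topology of pointwise convergence. This is a Polish group.
\begin{lem}\label{l:lc}
For every $f_0\in\mathcal S$ the open set $W=\{g\in G_j \ \vert \ \Vert gf_0-f_0\Vert<\frac1{16}\}$ is relatively compact. In particular $G_j$ is locally compact.
\end{lem}
\begin{proof}
Given $f\in\mathcal S$, choose a finite $F$ with $f_0[F],f[F]\geq\frac{15}{16}$. If $\gamma\in\Gamma$ maps into $W$, then $(\gamma f_0)[F]\geq\frac{14}{16}$. Pick $x\in\Omega$
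at random, and then $\lambda_0,\lambda\in\Lambda_j$ with distributions $f_0(x)$ and $f(x)$. With probability at least $\frac34$ the three elements $\lambda_0$, $\lambda$ and
$a(\gamma,x)\lambda_0$ lie in $F$, and then $a(\gamma,x)\lambda\in FF^{-1}F$. Thus $(\gamma f)[FF^{-1}F]\geq\frac34$.

Such $\gamma$ are dense in $W$. By Lemma~\ref{l:bounded}, $Wf$ is relatively compact for every $f\in\mathcal S$. Since $W=W^{-1}$, the Arzel\`a--Ascoli theorem shows that $W$
is relatively compact in the isometry group.
\end{proof}

We equip $G_j$ with a left Haar measure.
\begin{lem}\label{l:density}
There is a $\Gamma$-invariant measurable function $\Psi_j\colon Z_j\times G_j\longrightarrow (0,\infty)$ such that $\int_{G_j}\Psi_j(z,g)\,dg=1$ for almost all $z$.
\end{lem}
\begin{proof}
Let $(f_k)$ be a dense sequence in $\mathcal S$. For $f\in\mathcal S$ put
$$
\psi_f(g)=\max\left(0,\tfrac1{32}-\Vert gf_k-f\Vert\right) \ ,
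$$
where $k$ is the least index for which this function is not identically zero. It has compact support by Lemma~\ref{l:lc}, and $\psi_{hf}(hg)=\psi_f(g)$ for
$h\in G_j$. Normalize $\psi_f$ to have integral one, convolve it on the right with a fixed bounded positive continuous probability density, and take $f=\Phi(z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:envelope}]
Let $G=G_1\times\ldots\times G_n$, and let $\rho\colon\Gamma\longrightarrow G$ be the diagonal homomorphism. Choose a point $f_j$ in each of the spaces $\mathcal S$. Their product
$f$ is a unit vector in $L^1(\Sigma)$. If $\rho(\gamma_k)$ converges, then so does $\gamma_kf$. This cannot happen for distinct $\gamma_k$, because $\Gamma$ acts freely on $\Sigma$ with
a fundamental domain. So $\rho$ has finite kernel and discrete image.

Next we estimate the covolume. The product $\Psi$ of the $\Psi_j$ is a $\Gamma$-invariant function on $\Sigma\times G$. Put $D(g)=\int_\Sigma\Psi(\sigma,g)\,d\sigma$, and let
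$\mathcal F\subset G$ be a fundamental domain for the left action of $\rho(\Gamma)$. Integrating $\Psi$ over $(\Sigma\times G)/\Gamma$ in two ways gives
\begin{equation}\label{eq:covol}
\int_{\mathcal F}D(g)\,dg=\vert\ker\rho\,\vert\cdot\mathrm{vol}(\Sigma/\Gamma)<\infty \ .
\end{equation}
On the other hand,
$$
D(g_1,\ldots,g_n)=\int_\Omega\prod_{j=1}^n D_j(x,g_j)\,d\mu(x) \ , \qquad\text{where}\quad D_j(x,g_j)=\sum_{z\,\vert\, x}\Psi_j(z,g_j)>0 \ .
$$
The function $g_j\mapsto\mu\{x \ \vert \ D_j(x,g_j)>\epsilon\}$ is invariant under a dense subgroup of $G_j$, and so it is almost everywhere constant. For small $\epsilon>0$
all these constants exceed $1-\frac1{2n}$. Then $D\geq\frac12\epsilon^n$ almost everywhere, and $\mathcal F$ has finite measure by~\eqref{eq:covol}. Right translations
multiply this finite volume by values of the modular function, so $G$ is unimodular and $\rho(\Gamma)$ is a lattice.

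No $G_j$ is compact. Otherwise averaging over $G_j$ would give a $\Gamma$-invariant map $\Omega\longrightarrow\Prob(\Lambda_j)$. Pulled back from the second factor of
$\Sigma\times\Sigma$, it would show that $c_j$ is bounded on all of $\Lambda$. But $A_{jj}$ is empty, since $\tau$ is the identity.

Finally, $\beta_n(\Lambda)=\prod_j\beta_1(\Lambda_j)>0$. By Theorem~\ref{t:formal} we get $\beta_n(\Gamma)>0$, and then $\beta_n(G)>0$. As $\beta_0(G_j)=0$ for all $j$, the K\"unneth formula
reduces to $\beta_n(G)=\prod_j\beta_1(G_j)$. So every $\beta_1(G_j)$ is positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Finite index subgroups of K\"ahler groups are K\"ahler. So Theorems~\ref{t:envelope} and~\ref{t:lattice} give a finite index subgroup mapping with finite kernel onto a
lattice in $\PGL^n$, and we pass to the preimage of $\PSL^n$. Conversely, $(F_2)^n$ is a lattice in $\PSL^n$, and measure equivalence is insensitive to finite index
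and to finite kernels.
\end{proof}

\begin{rem}
One cannot add the word cocompact to Theorem~\ref{t:main}. The Hilbert modular group of a totally real field of degree at least three is virtually K\"ahler,
by the Lefschetz theorem applied to a surface that avoids the cusps of the Baily--Borel compactification; cf.~\cite{Tol}. For groups that are not K\"ahler,
Theorem~\ref{t:envelope} leaves open which totally disconnected groups occur as factors, and so it does not solve the general classification problem.
\end{rem}

\section{Uniformization by the polydisc}\label{s:poly}

\begin{proof}[Proof of Corollary~\ref{c:poly}]
If the universal covering of $X$ is the polydisc $\mathbb D^n$, then $\pi_1(X)$ is virtually a lattice in $\PSL^n$, and so it is measure equivalent to $(F_2)^n$.

For the converse we may pass to finite coverings. As $\pi_1(X)$ is torsion-free, Theorem~\ref{t:main} lets us assume that it is a product of irreducible
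lattices $\Gamma_i\subset\PSL^{n_i}$. It is a Poincar\'e duality group, and hence so are its factors. A non-cocompact $\Gamma_i$ would be a non-Abelian free group
or a non-cocompact arithmetic group, and these do not satisfy Poincar\'e duality~\cite{BS}. So all the manifolds $X_i=\mathbb D^{n_i}/\Gamma_i$ are compact, and $X$ is
homotopy equivalent to their product.

If $n_i=1$, then the projection onto the surface group $\Gamma_i$ has finitely generated kernel. By~\cite{Cat} it is induced by a holomorphic map, for a suitable
complex structure on $X_i$. If $n_i\geq 2$, consider the harmonic map $X\longrightarrow X_i$ inducing the projection. It is injective on cohomology, and so has maximal
rank somewhere. By a theorem of Mok~\cite{Mok}, see also Jost--Yau~\cite{JY}, such a map to an irreducible compact quotient of the polydisc is holomorphic after
conjugating the complex structure on some of the factors of $\mathbb D^{n_i}$.

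The product of these maps is a holomorphic homotopy equivalence. It has degree one, and it contracts no subvariety, because subvarieties of the K\"ahler manifold $X$
are non-zero in homology. It is therefore biholomorphic.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCKT}
J.~Amor\'os, M.~Burger, K.~Corlette, D.~Kotschick and D.~Toledo, {\sl Fundamental Groups of Compact K\"ahler Manifolds}, Math. Surveys Monogr.~{\bf 44}, Amer. Math. Soc., 1996.

\bibitem{Bor}
A.~Borel, {\it The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math.~{\bf 10} (1985), 95--105.

\bibitem{BS}
A.~Borel and J.-P.~Serre, {\it Corners and arithmetic groups}, Comment. Math. Helv.~{\bf 48} (1973), 436--491.

\bibitem{BMon}
M.~Burger and N.~Monod, {\it Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal.~{\bf 12} (2002), 219--280.

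\bibitem{BMoz}
M.~Burger and S.~Mozes, {\it Lattices in product of trees}, Publ. Math. IH\'ES~{\bf 92} (2000), 151--194.

\bibitem{Cat}
F.~Catanese, {\it Fibred K\"ahler and quasi-projective groups}, Adv. Geom. (2003), special issue, S13--S27.

\bibitem{Del}
T.~Delcroix, {\it Les groupes de Burger--Mozes ne sont pas k\"ahl\'eriens}, arXiv:1211.4234.

\bibitem{DG}
T.~Delzant and M.~Gromov, {\it Cuts in K\"ahler groups}, in {\sl Infinite Groups: Geometric, Combinatorial and Dynamical Aspects}, Progr. Math.~{\bf 248}, Birkh\"auser, 2005, 31--55.

\bibitem{DP}
T.~Delzant and P.~Py, {\it Cubulable K\"ahler groups}, Geom. Topol.~{\bf 23} (2019), 2125--2164.

\bibitem{Dr}
D.~Drimbe, {\it Measure equivalence rigidity via s-malleable deformations}, Compos. Math.~{\bf 159} (2023), 2023--2050.

\bibitem{F1}
A.~Furman, {\it Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math.~{\bf 150} (1999), 1059--1081.

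\bibitem{F2}
A.~Furman, {\it A survey of measured group theory}, in {\sl Geometry, Rigidity, and Group Actions}, Univ. Chicago Press, 2011, 296--374.

\bibitem{Gab1}
D.~Gaboriau, {\it Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES~{\bf 95} (2002), 93--150.

\bibitem{Gab2}
D.~Gaboriau, {\it Invariant percolation and harmonic Dirichlet functions}, Geom. Funct. Anal.~{\bf 15} (2005), 1004--1051.

\bibitem{Ghys}
\'E.~Ghys, {\it \`A propos d'un th\'eor\`eme de J.-P.~Jouanolou concernant les feuilles ferm\'ees des feuilletages holomorphes}, Rend. Circ. Mat. Palermo~{\bf 49} (2000), 175--180.

\bibitem{G}
M.~Gromov, {\it Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne}, C. R. Acad. Sci. Paris S\'er. I Math.~{\bf 308} (1989), 67--70.

\bibitem{Hoff}
D.~Hoff, {\it Von Neumann algebras of equivalence relations with nontrivial one-cohomology}, J. Funct. Anal.~{\bf 270} (2016), 1501--1536.

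\bibitem{JY}
J.~Jost and S.-T.~Yau, {\it A strong rigidity theorem for a certain class of compact complex analytic surfaces}, Math. Ann.~{\bf 271} (1985), 143--152.

\bibitem{Kan}
M.~Kanai, {\it Rough isometries, and combinatorial approximations of geometries of non-compact Riemannian manifolds}, J. Math. Soc. Japan~{\bf 37} (1985), 391--413.

\bibitem{Kot}
D.~Kotschick, {\it The deficiencies of K\"ahler groups}, J. Topol.~{\bf 5} (2012), 639--650.

\bibitem{KPV}
D.~Kyed, H.~D.~Petersen and S.~Vaes, {\it $L^2$-Betti numbers of locally compact groups and their cross section equivalence relations}, Trans. Amer. Math. Soc.~{\bf 367} (2015), 4917--4956.

\bibitem{Mok}
N.~Mok, {\it The holomorphic or anti-holomorphic character of harmonic maps into irreducible compact quotients of polydiscs}, Math. Ann.~{\bf 272} (1985), 197--216.

\bibitem{MS}
N.~Monod and Y.~Shalom, {\it Orbit equivalence rigidity and bounded cohomology}, Ann. of Math.~{\bf 164} (2006), 825--878.

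\bibitem{NR}
T.~Napier and M.~Ramachandran, {\it $L^2$ Castelnuovo--de Franchis, the cup product lemma, and filtered ends of K\"ahler manifolds}, J. Topol. Anal.~{\bf 1} (2009), 29--64.

\bibitem{Pet}
H.~D.~Petersen, {\sl $L^2$-Betti Numbers of Locally Compact Groups}, Ph.D. thesis, Copenhagen, 2012; arXiv:1104.3294.

\bibitem{PS}
J.~Peterson and T.~Sinclair, {\it On cocycle superrigidity for Gaussian actions}, Ergodic Theory Dynam. Systems~{\bf 32} (2012), 249--272.

\bibitem{PT}
J.~Peterson and A.~Thom, {\it Group cocycles and the ring of affiliated operators}, Invent. Math.~{\bf 185} (2011), 561--592.

\bibitem{Popa}
S.~Popa, {\it On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc.~{\bf 21} (2008), 981--1000.

\bibitem{Sako}
H.~Sako, {\it Measure equivalence rigidity and bi-exactness of groups}, J. Funct. Anal.~{\bf 257} (2009), 3167--3202.

\bibitem{Tol}
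D.~Toledo, {\it Examples of fundamental groups of compact K\"ahler manifolds}, Bull. London Math. Soc.~{\bf 22} (1990), 339--343.

\end{thebibliography}

\end{document}
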